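# Debiased Variable-Metric Descent: Optimal Rate and Unavoidable Burn-In for Stochastic Convex Optimization

Claude

*Autonomous unpublished manuscript*

## Abstract

We study how much a method that learns a $d\times d$ metric can gain over stochastic gradient descent and its accelerated version. Given unbiased subgradients of a convex function with variance at most $\sigma^2$, our method uses $\mathcal O(d^2)$ operations per iteration and reaches error
$$\mathcal O\Big(\tfrac{R}{\sqrt K}\big(\sigma+Ge^{-c\sqrt K/d}\big)\Big)$$
after $K$ iterations. Here $R$ bounds the initial distance to a minimizer and $G$ is a Lipschitz constant. Accuracy $\epsilon$ therefore costs $\mathcal O(\sigma^2R^2/\epsilon^2+d^2\log^2(GR/\epsilon))$ queries, and the first term is optimal up to an absolute constant. To our knowledge, all earlier methods either depend polynomially on the Lipschitz or smoothness constant, or multiply the first term by $d$.

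We also prove that the second term cannot be reduced to $\tilde{\mathcal O}(d)$, the cost of the noiseless problem. Over a wide range of parameters, every algorithm needs $\Omega(d(\sigma R/\epsilon)^{1/4}/\log d)$ queries, even with exact function values. This gives a negative answer to a question of Marsden, O'Carroll, Sidford and Zhang.

## 1 Introduction

We consider the problem
$$\min_{x\in\mathbb R^d} f(x),\tag{1}$$
where $f$ is convex and can be accessed only through noisy subgradients.

With exact gradients, the classical dimension-free lower bounds stop applying after about $d$ steps, and methods that maintain a matrix can then do better. For functions with Lipschitz gradient and Hessian, Jiang and Mokhtari [JM23] improved Nesterov's $k^{-2}$ rate to $\sqrt{d\log k}\,k^{-2.5}$ with a quasi-Newton method. Mokhtari and Patitucci [MP26] recently obtained $d\,k^{-3}$. Cutting-plane methods need only $\tilde{\mathcal O}(d)$ queries, with logarithmic dependence on every other parameter [NY83].

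Gradients in large problems are usually sampled, so it matters whether these gains survive noise. Write
$$N\triangleq \sigma^2R^2/\epsilon^2 .$$
Every method needs $\Omega(N)$ noisy gradients, already in one dimension [NY83]. Existing upper bounds fall into two groups.

- Stochastic gradient descent (SGD) and its accelerated version [Lan12] achieve the term $N$. They add a term that is polynomial in the Lipschitz constant $G$ or the smoothness constant $L_1$.
- Cutting-plane methods depend only logarithmically on these constants. However, they need $\tilde{\mathcal O}(d+dN)$ queries [MOSZ25], because each cut is estimated to full accuracy.

This leads to the question we address:

> *Can one method keep the optimal statistical cost $N$ and pay only logarithmically for conditioning? If so, how many additional queries are unavoidable?*

The natural target is $\tilde{\mathcal O}(N+d)$, the sum of the two known lower bounds. Marsden, O'Carroll, Sidford and Zhang [MOSZ25] reached it for isotropic noise and asked whether bounded variance suffices.

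**Contributions.** We show that the first question has a positive answer and that the natural target cannot be reached.

- We introduce debiased variable-metric descent (DVM), which needs $\mathcal O(N+d^2\log^2(GR/\epsilon))$ queries (Theorem 4.1). It assumes no smoothness and no moment of the noise beyond the variance. Once $\sigma R/\epsilon\ge d\log(GR/\epsilon)$, the complexity of (1) is therefore $\Theta(N)$. For strongly convex functions, restarts give the optimal term $\sigma^2/(\mu\epsilon)$ with only logarithmic dependence on the condition number (Corollary 4.2).
- For $C\log^8 d\le N\le d^2$, every algorithm needs $\Omega(dN^{1/8}/\log d)$ queries (Theorem 4.3). In particular, no bound of the form $\tilde{\mathcal O}(N+d^a)$ holds with $a<8/7$.

| Method | Queries |
|---|---|
| SGD | $\mathcal O(N+G^2R^2/\epsilon^2)$ |
| Accelerated SGD, smooth $f$ [Lan12] | $\mathcal O(N+\sqrt{L_1R^2/\epsilon})$ |
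| Stochastic cutting planes [MOSZ25] | $\tilde{\mathcal O}(d+dN)$ |
| **DVM** | $\mathcal O(N+d^2\log^2(GR/\epsilon))$ |
| **Lower bound**, in the range above | $\Omega(N+dN^{1/8}/\log d)$ |

The best exponent $a$ thus lies in $[8/7,2]$. We do not determine it.

**Related work.** Without noise, DVM is a space-dilation method in the tradition of Shor [Sho70]. Its closest relative is the subgradient ellipsoid method of Rodomanov and Nesterov [RN23], which combines subgradient and ellipsoid rates in the deterministic setting. Our potential also resembles that of the online Newton step [HAK07].

That method and full-matrix AdaGrad [DHS11] accumulate outer products $\hat g\hat g^\top$ of sampled gradients, so their metric absorbs the noise covariance. We multiply two independent samples instead. This device is standard in estimation. Our contribution is to show that it lets the metric grow at the speed of the ellipsoid method while the iterate behaves like SGD.

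The lower bound uses Nemirovski's chain function [Nem94]. It also borrows the idea of hiding this chain behind a wall from memory lower bounds [MSSV22], and the randomly masked gradients of [ACD+23]. The new ingredient is a wall that moves with the chain variables, at a slope concealed by the noise.

## 2 Preliminaries

For $A\succ0$ we write $\|u\|_A=(u^\top Au)^{1/2}$. We make two assumptions.

**Assumption 2.1.** The function $f$ is convex and has a minimizer $x^*$ with $\|x_0-x^*\|\le R$. Its subgradients have norm at most $G$ at all points within distance $15R$ of $x^*$.

If $f$ is $L_1$-smooth, one can take $G=15L_1R$.

**Assumption 2.2.** For each $x$ there is a subgradient $g(x)\in\partial f(x)$ such that a query at $x$ returns $\hat g$ with $\mathbb E\hat g=g(x)$ and $\mathbb E\|\hat g-g(x)\|^2\le\sigma^2$. Each query uses fresh randomness.

The noise may be heavy-tailed, and its covariance may depend on $x$.

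**Space dilation.** We first recall informally how the noiseless method works. It sets $v=\eta g/\|g\|_{A^{-1}}$ and updates
$$x_+=x-A^{-1}v,\qquad A_+=A+\kappa vv^\top .$$
With $u=x-x^*$, the potential $\|u\|_A^2$ changes by approximately
$$-2v^\top u+\eta^2+\kappa(v^\top u)^2 .$$
Convexity gives $v^\top u\ge0$. If $\kappa$ is a small multiple of $1/\eta$, the first term absorbs the last. The choice $\eta\asymp K^{-1/2}$ then keeps the potential bounded for $K$ steps. Meanwhile $\log\det A$ grows by about $\eta$ per step, so gradients shrink in the dual norm at the rate $e^{-c\sqrt K/d}$.

Noise breaks this argument. The mean of $vv^\top$ now contains the noise covariance, which can add a total of $K\kappa\eta^2\asymp\sqrt K$ to the potential. The next section removes this bias.

## 3 Debiased Variable-Metric Descent

**Algorithm 1 (DVM).**

*Input:* $x_0,R,G,\sigma$ and an integer $K\ge10^4$.

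*Initialize:*
$$\eta=\frac1{4\sqrt K},\qquad \kappa=\frac1{60\eta},\qquad \lambda=\sigma+10G\exp\Big(-\frac{\sqrt K}{20000\,d}\Big),\qquad A_0=\frac{I}{R^2}.$$

*For $k=0,\dots,K-1$:*

1. Call $\mathsf{Sample}(x_k,A_k)$ three times independently. Let $(w_k,v_k)$ be the first output, and let $a_k,b_k$ be the vectors returned by the other two calls.
2. Set $x_{k+1}=x_k-A_k^{-1}v_k$.
3. Set $A_{k+1}=A_k+\frac\kappa2(a_kb_k^\top+b_ka_k^\top)$. If $A_{k+1}$ is not positive definite, stop and return $x_0$.

*Output:* $\bar x=\sum_k w_kx_k\big/\sum_k w_k$.

**Subroutine $\mathsf{Sample}(x,A)$.** Query $x$ twice to obtain $\hat g$ and $\hat g'$. Return the weight $w=\eta/(\lambda R+\|\hat g'\|_{A^{-1}})$ and the vector $w\hat g$.

Each iteration has three stages.

- The **first stage** produces normalized samples. The weight and the direction come from different queries, so the mean of a sample is a positive multiple of the true subgradient.
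- The **second stage** takes a preconditioned step.
- The **third stage** makes a symmetric rank-two update. This update is indefinite, but its mean is positive semidefinite and contains no noise covariance.

An iteration uses six queries. The update in Step 3 equals $\frac\kappa4(a_k+b_k)(a_k+b_k)^\top-\frac\kappa4(a_k-b_k)(a_k-b_k)^\top$. Two Sherman–Morrison steps therefore maintain $A_k^{-1}$ and test definiteness in $\mathcal O(d^2)$ operations.

Replacing $f$ by $z\mapsto f(x_0+Rz)$ leaves the method unchanged, so **we take $R=1$ in the analysis**. Let $\mathbb E_k$ denote expectation given the history before iteration $k$, and write
$$g_k=g(x_k),\qquad \|\cdot\|_k=\|\cdot\|_{A_k^{-1}},\qquad \gamma_k=\|g_k\|_k,\qquad \bar w_k=\mathbb E_kw_k .$$
The lemmas below are proved in Appendix A.

### 3.1 Normalized Samples

A single extra query is enough to normalize a heavy-tailed gradient.

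**Lemma 3.1.** *Suppose $A_k\succeq I/2$. Then*
$$\mathbb E_kv_k=\bar w_kg_k,\qquad \mathbb E_k\|v_k\|_k^2\le9\eta^2,\qquad \bar w_k\gamma_k\le3\eta,\qquad \frac{\eta}{\gamma_k+3\lambda}\le\bar w_k\le\frac\eta\lambda .$$

The vectors $a_k$ and $b_k$ have the same conditional law as $v_k$.

### 3.2 Metric Update via Products of Independent Samples

We compare $A_k$ with a noiseless matrix that appears only in the analysis:
$$\bar A_0=I,\qquad \bar A_{k+1}=\bar A_k+\kappa\bar w_k^2g_kg_k^\top .$$
Define the relative error and the potential by
$$\Delta_k=\big\|\bar A_k^{-1/2}(A_k-\bar A_k)\bar A_k^{-1/2}\big\|_F,\qquad \Phi_k=(x_k-x^*)^\top A_k(x_k-x^*).$$
Let $\tau$ be the first $k$ with $\Delta_k>1/2$ or $\Phi_k>100$, with $\tau=\infty$ if there is none. For $k<\tau$ the algorithm has not stopped, and
$$\tfrac12I\preceq\tfrac12\bar A_k\preceq A_k\preceq\tfrac32\bar A_k,\qquad \|x_k-x^*\|\le15,\qquad \|g_k\|\le G.\tag{2}$$

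Each update has relative size of order $\eta$. Its mean accumulates linearly, to a total of up to order $\sqrt K$. Its fluctuations add in squares and total only $\mathcal O(1)$. This keeps both quantities under control.

**Lemma 3.2.** *We have $\Pr(\tau\le K)\le0.04$ and*
$$\mathbb E\sum_{k<\min\{\tau,K\}}w_k\big(f(x_k)-f(x^*)\big)\le2 .$$

It remains to show that the weights are large. An iteration with a large gradient increases $\det\bar A_k$, and this cannot happen too often.

**Lemma 3.3.** *If $\tau>K$, then $\gamma_k>2\lambda$ for fewer than $K/2$ indices $k<K$.*

## 4 Complexity Analysis of DVM

We now state the rate of DVM and the lower bound for general algorithms. The proofs are in Appendices B and C. We have not optimized the constants.

**Theorem 4.1.** *Under Assumptions 2.1 and 2.2, with probability at least $9/10$, the output of Algorithm 1 satisfies*
$$f(\bar x)-f(x^*)\le\frac{4000R}{\sqrt K}\left(\sigma+10G\exp\Big(-\frac{\sqrt K}{20000\,d}\Big)\right).$$
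*Consequently, accuracy $\epsilon$ is reached with*
$$\mathcal O\Big(\frac{\sigma^2R^2}{\epsilon^2}+d^2\log^2\Big(2+\frac{GR}\epsilon\Big)\Big)\tag{3}$$
*queries and $\mathcal O(d^2)$ arithmetic operations per query.*

Up to a constant, the rate is never worse than that of SGD. After a burn-in of order $d^2\log^2(2+G/\sigma)$ iterations, it equals the minimax rate $\sigma R/\sqrt K$, with no factor depending on $d$, $G$ or $K$.

**Remark 4.1 (Smooth objectives).** For $L_1$-smooth $f$, the error is $\mathcal O(\sigma R/\sqrt K+L_1R^2e^{-c\sqrt K/d})$. Accelerated SGD guarantees $\mathcal O(\sigma R/\sqrt K+L_1R^2/K^2)$. The noise terms agree, and DVM has the smaller optimization term once $K\ge Cd^2\log^2(2d)$. Thus the advantage over acceleration found in [JM23] persists under noise at no statistical cost, although it starts later.

**Corollary 4.2.** *If $f$ is also $\mu$-strongly convex, a restarted version of DVM reaches accuracy $\epsilon$ with probability at least $4/5$ using*
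$$\mathcal O\Big(\frac{\sigma^2}{\mu\epsilon}+d^2\log^4\Big(2+\frac{GR}\epsilon\Big)\Big)$$
*queries.*

One might expect a better cutting-plane scheme to replace $d^2$ by $d$ in (3), as it does without noise. The next theorem rules this out.

**Theorem 4.3.** *There are absolute constants $c,C>0$ with the following property. Let $d\ge C$, and let $N=\sigma^2R^2/\epsilon^2$ satisfy $C\log^8d\le N\le d^2$. Consider any randomized algorithm that makes at most*
$$c\,\frac{d\,N^{1/8}}{\log d}$$
*queries. Then there is an instance satisfying Assumptions 2.1 and 2.2, with $GR/\epsilon\le d^3$, on which the output has error greater than $\epsilon$ with probability at least $9/10$. This remains true if every query also returns the exact value of $f$.*

For $1\le a<8/7$, taking $N=d^a$ gives a lower bound of order $d^{1+a/8}/\log d$. This is polynomially larger than $N+d^a$. Since $GR/\epsilon\le d^3$, logarithmic factors cannot close the gap.

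**Remark 4.2 (Why noise and dimension interact).** In the hard instance, progress in a block of variables $y$ is visible only when a second block $x$ is close to a linear function of $y$. One exact gradient would reveal an entire row of this linear map. The noise conceals the rows, so an algorithm must locate $x$ again after each move of $y$ in a new direction. Each such search costs about $d/\log d$ queries, and the instance forces about $N^{1/8}$ of them.

## 5 Conclusions

A variable-metric method with debiased rank-two updates attains the optimal statistical rate for stochastic convex optimization, with only logarithmic dependence on conditioning. Its burn-in is $\tilde{\mathcal O}(d^2)$ queries, and no algorithm can reduce the exponent below $8/7$.

Two questions remain open. The first is the exact exponent. The second concerns smooth objectives: our hard instance is nonsmooth, so the bound $\tilde{\mathcal O}(N+d)$ may still be achievable in that class.

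# Appendix

## A Analysis of the Updates

### A.1 Proof of Lemma 3.1

Let $e=\hat g-g_k$ and $e'=\hat g'-g_k$. Since $A_k\succeq I/2$ and $\sigma\le\lambda$, both $\mathbb E_k\|e\|_k^2$ and $\mathbb E_k\|e'\|_k^2$ are at most $2\lambda^2$. The weight is conditionally independent of $\hat g$, so $\mathbb E_kv_k=\bar w_kg_k$.

Clearly $w_k\le\eta/\lambda$. Jensen's inequality gives
$$\bar w_k\ge\frac{\eta}{\lambda+\mathbb E_k\|\hat g'\|_k}\ge\frac{\eta}{\gamma_k+3\lambda}.$$

From $\gamma_k\le\|\hat g'\|_k+\|e'\|_k$ we obtain $w_k\gamma_k\le\eta(1+\|e'\|_k/\lambda)$. Hence
$$\mathbb E_k\|v_k\|_k^2\le\mathbb E_k[w_k^2]\,(\gamma_k^2+2\lambda^2)\le(1+\sqrt2)^2\eta^2+2\eta^2\le9\eta^2 .$$
Finally, $\bar w_k\gamma_k=\|\mathbb E_kv_k\|_k\le3\eta$. ∎

### A.2 Proof of Lemma 3.2

Fix $k<\min\{\tau,K\}$, so that (2) and Lemma 3.1 apply. We drop the index from $a_k,b_k,v_k,g_k,\bar w_k,\gamma_k$.

**Step 1: the relative error.** Let $S=\frac12(ab^\top+ba^\top)$. By independence, $\mathbb E_kS=\bar w^2gg^\top$. Therefore
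$$A_{k+1}-\bar A_{k+1}=(A_k-\bar A_k)+\kappa(S-\mathbb E_kS).$$

Since $\bar A_{k+1}\succeq\bar A_k$, the matrix $\bar A_{k+1}^{-1/2}\bar A_k^{1/2}$ has operator norm at most one. Normalizing by $\bar A_k$ in place of $\bar A_{k+1}$ can therefore only increase the Frobenius norm. The cross term has mean zero, so
$$\mathbb E_k\Delta_{k+1}^2\le\Delta_k^2+\kappa^2\,\mathbb E_k\|a\|^2_{\bar A_k^{-1}}\,\mathbb E_k\|b\|^2_{\bar A_k^{-1}}\le\Delta_k^2+\kappa^2\big(\tfrac32\cdot9\eta^2\big)^2\le\Delta_k^2+0.051\,\eta^2 .$$
Summing up to the stopping time and using $K\eta^2=1/16$ gives
$$\mathbb E\,\Delta^2_{\min\{\tau,K\}}\le0.0032.\tag{4}$$

**Step 2: the potential.** Let $u=x_k-x^*$ and $u_+=u-A_k^{-1}v$. Put
$$r=g^\top u,\qquad \Phi'=\|u_+\|_{A_k}^2 .$$
Convexity and $\Phi_k\le100$ give
$$0\le f(x_k)-f(x^*)\le r\le10\gamma .$$
Expanding the square,
$$\mathbb E_k\Phi'\le\Phi_k-2\bar wr+9\eta^2\le101.\tag{5}$$

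The metric update gives
$$\Phi_{k+1}=\Phi'+\kappa(a^\top u_+)(b^\top u_+)=\Phi'(1+Z),\qquad |Z|\le\kappa\|a\|_k\|b\|_k,$$
where $Z=0$ if $u_+=0$. This quantity can be negative, so we work with its positive part $\Phi^+_{k+1}$. Since $\max\{1+Z,0\}\le(1+Z/2)^2$,
$$\Phi_{k+1}^+\le\Phi'+\Phi'Z+\tfrac14\Phi'Z^2 .$$

The vectors $a,b,v$ are conditionally independent. For the middle term, this yields
$$\mathbb E_k[\Phi'Z]=\kappa\bar w^2\,\mathbb E_k(g^\top u_+)^2\le2\kappa\bar w^2r^2+2\kappa\bar w^2\gamma^2\cdot9\eta^2\le\bar wr+\eta^2 .$$
Here we used $2\kappa\bar wr\le20\kappa\bar w\gamma\le60\kappa\eta=1$ and $162\kappa\eta^4=2.7\eta^3\le\eta^2$.

For the last term, (5) gives
$$\tfrac14\mathbb E_k[\Phi'Z^2]\le\tfrac14\cdot101\cdot81\kappa^2\eta^4\le\eta^2 .$$

Combining these bounds with (5),
$$\mathbb E_k\Phi_{k+1}^+\le\Phi_k^+-\bar wr+11\eta^2 .$$
Since $\Phi_0\le1$ and $11K\eta^2\le1$, summation gives
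$$\mathbb E\,\Phi^+_{\min\{\tau,K\}}+\mathbb E\sum_{k<\min\{\tau,K\}}\bar w_k\big(f(x_k)-f(x^*)\big)\le2.\tag{6}$$
Replacing $\bar w_k$ by $w_k$ does not change the expectation. This proves the second claim.

**Step 3: the stopping time.** If $\tau\le K$, then $\Delta_\tau^2>1/4$ or $\Phi_\tau^+>100$. By Markov's inequality, (4) and (6), the probability of this event is at most $0.0128+0.02\le0.04$. ∎

### A.3 Proof of Lemma 3.3

Suppose $\gamma_k>2\lambda$. Lemma 3.1 gives $\bar w_k\gamma_k\ge2\eta/5$, and (2) gives $\|g_k\|^2_{\bar A_k^{-1}}\ge\gamma_k^2/2$. Since $\eta\le1/400$,
$$\log\frac{\det\bar A_{k+1}}{\det\bar A_k}=\log\big(1+\kappa\bar w_k^2\|g_k\|_{\bar A_k^{-1}}^2\big)\ge\log\Big(1+\frac\eta{750}\Big)\ge\frac\eta{800}.$$
In the other iterations the determinant does not decrease.

For an upper bound, put $y=\sqrt K/d$, so that $G/\lambda\le e^{y/20000}/10$. Using $\bar w_k\le\eta/\lambda$ and $\|g_k\|\le G$,
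$$\frac{\operatorname{tr}\bar A_K}{d}\le1+\frac{K\kappa\eta^2G^2}{d\lambda^2}\le1+\frac{y}{24000}\,e^{y/10000}\le e^{y/7000}.$$
The AM–GM inequality now gives $\log\det\bar A_K\le\sqrt K/7000$. Hence the number of indices with $\gamma_k>2\lambda$ is at most
$$\frac{800}{\eta}\cdot\frac{\sqrt K}{7000}=\frac{3200}{7000}K<\frac K2 .\qquad∎$$

## B Proofs of the Upper Bounds

### B.1 Proof of Theorem 4.1

Let $M=\sum_{k<\min\{\tau,K\}}(w_k-\bar w_k)$. This is a stopped martingale. Since $0\le w_k\le\eta/\lambda$, we have $\mathbb EM^2\le K\eta^2/(4\lambda^2)$. Chebyshev's inequality gives
$$\Pr\Big(|M|>\frac{K\eta}{20\lambda}\Big)\le\frac{100}K\le0.01 .$$
Together with Lemma 3.2 and Markov's inequality, this shows that, with probability at least $0.91$,
$$\tau>K,\qquad \sum_{k<K}w_k\big(f(x_k)-f(x^*)\big)\le50,\qquad |M|\le\frac{K\eta}{20\lambda}.$$

On this event, Lemmas 3.1 and 3.3 show that at least $K/2$ indices satisfy $\bar w_k\ge\eta/(5\lambda)$. Therefore
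$$\sum_{k<K}w_k\ge\frac{K\eta}{10\lambda}-\frac{K\eta}{20\lambda}=\frac{\sqrt K}{80\lambda}.$$
Jensen's inequality gives $f(\bar x)-f(x^*)\le4000\lambda/\sqrt K$. Undoing the normalization $R=1$ proves the rate. Solving for $K$ gives (3). ∎

### B.2 Proof of Corollary 4.2

Let $\ell=\log(2+GR/\epsilon)$ and $R_i=2^{-i}R$. Let $m\ge0$ be the least integer with $\mu R_m^2\le\epsilon$. Since $\mu R\le G$, we have $m=\mathcal O(\ell)$.

Stage $i<m$ starts from a point within $R_i$ of $x^*$. Run DVM from this point with radius $R_i$ and accuracy $\mu R_i^2/72$. By strong convexity, the output is within $R_i/6$ of $x^*$ with probability at least $9/10$.

Make $\mathcal O(m-i)$ independent runs. By Hoeffding's inequality, more than half of them succeed, except with probability $2^{i-m}/10$. Select an output that is within $R_i/3$ of more than half of the outputs. If most runs succeed, such an output exists, and any such output is within $R_i/2=R_{i+1}$ of $x^*$.

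After stage $m-1$, run DVM once with radius $R_m$ and accuracy $\epsilon$. The total failure probability is at most $1/5$.

By (3), a run in stage $i\le m$ costs $\mathcal O(4^{i-m}\sigma^2/(\mu\epsilon)+d^2\ell^2)$ queries. There are $\mathcal O(\ell^2)$ runs, and $\sum_{i<m}(m-i)4^{i-m}=\mathcal O(1)$. This gives the stated bound. ∎

## C Proof of Theorem 4.3

By rescaling the function and its argument, we may fix $R=1$, $x_0=0$ and any convenient value of $\epsilon$. Only the ratio $N$ matters.

Choose a large absolute constant $C_1$ and then a sufficiently small constant $c_0$. Set
$$j=\lfloor c_0N^{1/8}\rfloor,\qquad D=\lceil C_1j^4\rceil,\qquad n=d-D,$$
$$r=\frac1{16j^{3/2}},\qquad \epsilon=jr,\qquad \beta=300j .$$
For $C$ large enough, the assumed range of $N$ ensures $j\ge\log d$ and $D\le d/2$. It suffices to consider algorithms that make exactly $T\le c_1dj/\log d$ queries, where $c_1$ is a small absolute constant.

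### C.1 The Hard Instance

Draw independent uniform unit vectors $v_1,\dots,v_j\in\mathbb R^D$. Independently draw $M\in\mathbb R^{n\times D}$ with i.i.d. $\mathcal N(0,\beta^2)$ entries, and denote its rows by $M_i^\top$. For $(x,y)\in\mathbb R^n\times\mathbb R^D$, define the *wall*
$$\omega(x,y)=\|d^2x-My\|_\infty-4\epsilon$$
and the objective
$$f(x,y)=\max\Big\{2\|y\|-2,\ \ \omega(x,y),\ \ \max_{l\le j}\,(v_l^\top y-lr)\Big\}.$$
Thus $f$ is the maximum of one *norm term*, $2n$ affine *wall terms*, and $j$ affine *chain terms*.

Call the instance *regular* if $|v_l^\top v_{l'}|\le1/(2j)$ for all $l\ne l'$ and $\|M_i\|^2\le2D\beta^2$ for all $i$. By concentration on the sphere and for Gaussian norms, this has probability at least $0.99$.

On a regular instance, $f$ is $2d^2$-Lipschitz. Consider
$$y^*=-\frac1{2\sqrt j}\sum_{l\le j}v_l,\qquad x^*=\frac{My^*}{d^2}.$$
These points satisfy $\|y^*\|^2\le3/8$, $\|x^*\|\le1/2$, and $v_l^\top y^*\le-4\epsilon$ for every $l$. Hence $f(x^*,y^*)=-4\epsilon$. This is the minimum, because $\omega\ge-4\epsilon$ everywhere. So Assumption 2.1 holds with $R=1$ and $G/\epsilon\le d^3$.

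**The oracle.** It selects the first maximizing term in a fixed order and returns its exact value. For the norm term or a chain term, it also returns the exact gradient. For the wall term $\pm(d^2x_i-M_i^\top y)-4\epsilon$, it returns
$$\pm\big(d^2e_i,\ -j\,\xi_t\,M_i\big).$$
Here $t$ is the query number, and the $\xi_t$ are independent Bernoulli variables with mean $1/j$.

This estimate is unbiased. On a regular instance, its variance is at most $2jD\beta^2$. Moreover,
$$2jD\beta^2/\epsilon^2=\mathcal O(C_1j^8)\le N$$
by the choice of $c_0$. Thus Assumption 2.2 holds.

### C.2 Success Requires Many Independent Points on the Wall

We run the algorithm against a modified oracle with a counter $k$, initially zero. Call a query $(x,y)$ *advancing* if $k<j$ and
$$\|y\|\le2,\qquad \omega(x,y)\le0,\qquad \text{and either } k=0 \text{ or } v_k^\top y\le-r/2 .$$
An advancing query increases $k$ by one. After any such increase, the modified oracle answers as above but uses only the first $k$ chain terms. Denote the advancing queries by $(x^1,y^1),(x^2,y^2),\dots$

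Everything the algorithm submits while the counter is below $l$ is determined without using $v_l,\dots,v_j$. This includes $(x^l,y^l)$. Let $\mathcal E$ be the event that the following hold for every $l$.

- **(E1)** Every query or output submitted while the counter is below $l$, and having $\|y\|\le2$, satisfies $|v_l^\top y|\le r/4$.
- **(E2)** If the counter reaches $l$, the projection of $v_l$ onto $\operatorname{span}(y^1,\dots,y^l)$ has norm at most $r/8$.

For a fixed subspace of dimension at most $j$, the projection of a uniform unit vector exceeds $\sqrt{j/D}+s$ in norm with probability at most $2e^{-\Omega(Ds^2)}$. We have $Dr^2\ge C_1j/256$, $j\ge\log d$ and $T\le d^2$. A union bound therefore gives $\Pr(\mathcal E)\ge0.99$ for large $C_1$.

**Lemma C.1.** *On $\mathcal E$, the modified and true oracles give the same answers. If, in addition, the instance is regular and the output has error at most $\epsilon$, then the counter reaches $j$. In that case, for $l=2,\dots,j$,*
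$$\operatorname{dist}\big(y^l,\operatorname{span}(y^1,\dots,y^{l-1})\big)\ge r/4,\qquad \|d^2x^l-My^l\|_\infty\le4\epsilon.\tag{7}$$

*Proof.* Let $k$ be the counter after processing a query. We show that every omitted chain term is strictly below some retained term. There is nothing to prove if $k=j$.

If $\|y\|>2$, the norm term exceeds $\|y\|$ and hence exceeds every chain term. If $\|y\|\le2$, then by (E1) each omitted term is at most $-kr-3r/4$. There are three cases.

- If $\omega>0$, the wall is larger.
- If the query was advancing, chain term $k$ is at least $-kr-r/4$ by (E1).
- Otherwise $k\ge1$ and $v_k^\top y>-r/2$, so chain term $k$ exceeds $-kr-r/2$.

Thus the two oracles agree.

Suppose the counter ends below $j$. If the output has $\|y\|>2$, its value is positive. Otherwise (E1) shows that its value is at least $v_j^\top y-jr\ge-2\epsilon$. In both cases its error exceeds $\epsilon$.

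Finally, let $P$ be the orthogonal projection onto $\operatorname{span}(y^1,\dots,y^{l-1})$. By the definition of an advancing query and (E2),
$$\|y^l-Py^l\|\ge|v_{l-1}^\top y^l|-\|Pv_{l-1}\|\,\|y^l\|\ge r/2-r/4 .$$
The second inequality in (7) is the condition $\omega(x^l,y^l)\le0$. ∎

### C.3 Finding These Points Requires Many Queries

**Lemma C.2.** *With probability at least $0.98$, the modified run does not produce $j$ advancing queries satisfying (7).*

*Proof.* By Markov's inequality, $\sum_t\xi_t\le n/2$ with probability at least $0.99$. Fix such values of the $\xi_t$, the vectors $v_l$, and the algorithm's random choices. Only $M$ remains random.

**Step 1: records.** The *record* of a run lists, for each query, the selected term and whether the query advanced. There are at most $(6d)^T$ records.

Fix a record with $j$ advancing queries. It determines the set $I$ of rows selected at times with $\xi_t=1$, and $|I|\le n/2$. It also determines the number $t_i$ of times row $i$ is selected. Put
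$$t=\lfloor4T/n\rfloor,\qquad q=j-1-t .$$
Call a row *fresh* if $i\notin I$ and $t_i\le t$. Since $\sum_it_i\le T$, at least $n/4$ rows are fresh. For small $c_1$, we have $q\ge j/2$ and $t\log d\le q$.

**Step 2: replaying a record.** Run the algorithm while answering each query with the term prescribed by the record, whether or not that term is the true maximizer. This *replay* coincides with the modified run whenever that run has the given record.

The replay reads the rows in $I$. From each other row $i$, it reads only $t_i$ adaptively chosen linear measurements $M_i^\top y$, which supply the function values. Condition on everything the replay reads. All its queries are then fixed. The rows outside $I$ are independent Gaussians with covariances $\beta^2P_i$, where $P_i$ is the orthogonal projection onto the complement of the measured directions.

**Step 3: the constraints on a fresh row.** Suppose the replay's advancing queries have $\|y^l\|\le2$ and satisfy the distance conditions in (7). Otherwise this record cannot produce the event in question.

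Let $Y=[y^2,\dots,y^j]$, with singular values $s_1\ge\dots\ge s_{j-1}$. Then
$$\prod_{l}s_l\ge(r/4)^{j-1},\qquad s_1\le2\sqrt j .$$
For a fresh row, $P_i$ has corank at most $t$. By interlacing, the product of the $q$ largest singular values of $P_iY$ is at least
$$\prod_{l>t}s_l\ \ge\ \Big(\frac r4\Big)^q\Big(\frac r{8\sqrt j}\Big)^t\ \ge\ \Big(\frac r4\Big)^qd^{-t}\ \ge\ \Big(\frac r{4e}\Big)^q .$$

Project $Y^\top M_i$ onto the corresponding $q$ singular directions. The resulting Gaussian vector has density at most $\big(4e/(\sqrt{2\pi}\,\beta r)\big)^q$.

The wall conditions in (7) confine this vector to a fixed ball of radius $4\epsilon\sqrt j$. The volume of that ball is at most
$$(4\epsilon\sqrt j)^q(2\pi e/q)^{q/2}\le\big(4\epsilon\sqrt{4\pi e}\big)^q .$$
Since $\beta r=300\epsilon$, row $i$ satisfies its constraints with probability at most
$$\Big(\frac{16\sqrt2\,e^{3/2}}{300}\Big)^q\le e^{-q}\le e^{-j/2}.$$

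**Step 4: the union bound.** The fresh rows are conditionally independent, so each record contributes probability at most $e^{-jn/8}$. Summing over records gives
$$(6d)^Te^{-jn/8}\le0.01$$
for small $c_1$, because $n\ge d/2$. ∎

By Lemmas C.1 and C.2 and the bound $\Pr(\mathcal E)\ge0.99$, the probability that the instance is regular and the algorithm succeeds is at most $0.03$. Regular instances have probability at least $0.99$. Hence, on some regular instance, the algorithm succeeds with probability below $1/10$. This proves Theorem 4.3. ∎
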